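\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{es}[thm]{Example}
\newtheorem{alg}{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator*{\minimize}{minimize}

\title[A quasi-Newton method with near-optimal spectral complexity]{A forward-backward quasi-Newton method with near-optimal spectral complexity}
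\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a quadratic function, the conjugate gradient method pays only additively for large eigenvalues of the Hessian. We show that the same can be achieved on convex composite problems $f+g$. Let the curvature of $f$ be bounded by an unknown matrix $H$ with eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$, and let $R$ bound the distance to a solution. We give a deterministic forward-backward quasi-Newton method that reaches accuracy $\eps$ with $\widetilde O(\min_r\{r+\sqrt{\lambda_{r+1}R^2/\eps}\})$ gradient evaluations. For every $H$ this is optimal among deterministic methods up to logarithmic factors, even if $H$ is known and $f$ is quadratic. The method also attains the rate $O(\tr(H)R^2/k^3)$, to be compared with $O(\lambda_1R^2/k^2)$ for accelerated forward-backward splitting. The bounds are global and independent of the dimension, and they need neither second derivatives nor nondegeneracy. They extend to linear rates under quadratic growth and to nonsmooth $f$. The analysis combines a variable-metric forward-backward envelope with a regularized method of inscribed ellipsoids.
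\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the number of gradient evaluations needed to solve
\begin{equation}\label{eq:P}
\minimize_{x\in\R^n}\ \varphi(x)=f(x)+g(x),
\end{equation}
where $f$ is convex and given by a first-order oracle, and $g$ is a known closed convex function. In applications such as the lasso or sparse logistic regression, evaluating $\nabla f$ takes products with the data matrix, whereas the proximal mapping of $g$ is inexpensive.

If $\nabla f$ is $L$-Lipschitz and a solution lies within distance $R$ of the starting point, accelerated forward-backward splitting has error $O(LR^2/k^2)$ after $k$ steps \cite{BT,Ne13}. Quasi-Newton methods often do much better. Stella, Themelis and Patrinos \cite{STP} apply them to the forward-backward envelope of $\varphi$ and report large savings in matrix-vector products over the accelerated method. Their theory gives a global rate $O(1/k)$, and superlinear convergence near a nondegenerate solution. This leaves a basic question: can curvature learned from gradients improve on the \emph{global} rate of the accelerated method, in any dimension and without second-order assumptions?

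In terms of $L$ alone it cannot \cite{NY}. We therefore describe the smoothness of $f$ by a positive semidefinite matrix $H$ such that
\begin{equation}\label{eq:H}
f(x')\le f(x)+\ip{\nabla f(x)}{x'-x}+\tfrac12\ip{x'-x}{H(x'-x)}\qquad\text{for all }x,x',
\end{equation}
with eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$. One can always take $H=LI$, but for models built from data a matrix with decaying spectrum is often available. When $f$ is quadratic and $g=0$, conjugate gradients dispose of $r$ large eigenvalues in $r$ steps and then proceed as if $L=\lambda_{r+1}$ \cite{AL}. That argument rests on matrix polynomials and has no counterpart for other functions.

The existing results beyond quadratics are of three kinds. The first assumes a Lipschitz Hessian or self-concordance. It includes explicit rates for classical quasi-Newton methods \cite{RN,JJM} and the rate $O(\min\{k^{-2},\sqrt{n\log k}\,k^{-5/2}\})$ of Jiang and Mokhtari \cite{JM}; see also \cite{MP}. It also includes the work of Liu et al.\ \cite{Liu}, who obtain dimension-free spectral bounds for quadratics and extend them at a cost that depends on the Lipschitz constant of the Hessian. The second kind assumes more structure: access to $H$ \cite{DR}, or a decomposition of $f$ along orthogonal subspaces \cite{Ke}. The third kind combines acceleration with cutting planes. Nesting the two over a known $r$-dimensional block \cite{Gl} gives the \emph{product} of their complexities. Bubeck and Lee \cite{BL} interleave them and observe behavior similar to BFGS, without proving a rate better than those of the ingredients. To our knowledge, an additive bound under \eqref{eq:H} alone was not known, even for $g=0$ and known $H$.

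Our contributions are as follows. We give a method that is told $R$ and a bound $\Delta$ on the initial gap, but nothing about $H$. For every $r\ge0$ simultaneously, it reaches accuracy $\eps$ with
\begin{equation}\label{eq:main}
O\Bigl(\sqrt{\lambda_{r+1}R^2/\eps}+\bigl(1+r\log(2+\lambda_1R^2/\eps)\bigr)\log(\Delta/\eps)\Bigr)
\end{equation}
evaluations of $f$ and $\nabla f$. The choice $r=0$ gives the accelerated bound, and $r=n$ gives a cutting-plane bound. The same method needs only
\[
O\bigl((\tr(H)R^2/\eps)^{1/3}+\log(\Delta/\eps)\bigr)
\]
evaluations. Under quadratic growth with modulus $\mu$, the factor $\sqrt{L/\mu}$ in the linear rate can be replaced by $(\tr(H)/\mu)^{1/3}$. If $f$ is nonsmooth along $r$ unknown directions, the extra cost is additive and nearly linear in $r$. We show that \eqref{eq:main} is optimal for every $H$ up to its logarithmic factors. We also show that a bound on the spectrum of each individual Hessian cannot replace \eqref{eq:H}.

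These bounds count evaluations of $f$ and $\nabla f$ only. As in proximal quasi-Newton methods \cite{LSS,BFO}, and unlike in \cite{STP}, an iteration solves auxiliary problems. They do not involve $f$, and their number of unknowns does not depend on $n$ (Remark~\ref{rem:cost}).

Several ingredients are borrowed. The envelope and the test that triggers a change of metric come from \cite{STP}, and the trace-determinant argument from Byrd and Nocedal \cite{BN}. The idea that each step should either make progress or improve a model appears in \cite{JM,KOS}. Accelerated localization goes back to Lan \cite{Lan}, and the use of margins in center-point methods to \cite{GNT}. The slack in the smoothness inequality is that of \cite{DGN,Ne15}. Lemma~\ref{lem:cut} is a regularized version of the volume inequality for inscribed ellipsoids \cite{TKE,Kh}. The new step is to observe that a failed accelerated step gives a cut with a large margin in the learned metric, and to charge these cuts to one potential in which the two complexities add.

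Section~\ref{sec:fbe} studies the envelope in a variable metric, and Section~\ref{sec:loc} the localization rule. Section~\ref{sec:alg} presents the method and its complexity, and Section~\ref{sec:low} the lower bounds. The longer proofs are collected in the Appendix.

\subsection{Notation and background}
For $M\succeq0$ we write $\|x\|_M^2=\ip{x}{Mx}$. The eigenvalues of $M$ are $\lambda_1(M)\ge\lambda_2(M)\ge\cdots$, with $\lambda_j(M)=0$ for $j>n$. Logarithms are natural and $\log_+t=\max\{\log t,0\}$. For $\beta>0$ let
\[
d_\beta(M)=\sum_j\log_+\bigl(\lambda_j(M)/\beta\bigr).
\]
Constants in $O(\cdot)$ are universal unless indicated otherwise.

\subsection{The problem class}
The following is assumed throughout.

\begin{ass}\label{ass}
The function $f:\R^n\to\R$ is convex, $g$ is proper, closed and convex, and $X_\star=\argmin\varphi$ is nonempty. A \emph{call} at $x$ returns $f(x)$ and a subgradient, denoted $\nabla f(x)$.
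\end{ass}

Let $\varphi_\star=\min\varphi$ and $D(x',x)=f(x')-f(x)-\ip{\nabla f(x)}{x'-x}\ge0$. For $\delta\ge0$ define
\[
\cH(\delta)=\bigl\{H\succeq0\ \big|\ D(x',x)\le\tfrac12\|x'-x\|_H^2+\delta\ \text{ for all }x,x'\bigr\}.
\]
Thus \eqref{eq:H} says that $H\in\cH(0)$. Positive $\delta$ serves to cover nonsmooth $f$. All our upper bounds follow from one estimate in terms of the next quantity.

\begin{defin}[Spectral complexity]\label{def:N}
For $\eps,R>0$, let $N(\eps,R)$ be the least integer $K\ge1$ for which some $H\in\cH(\eps/(64K))$ satisfies
\[
d_{\eps K^2/R^2}(H)\le K.
\]
If there is no such integer, $N(\eps,R)=\infty$.
\end{defin}

\section{Forward-backward envelope in a variable metric}\label{sec:fbe}

\begin{defin}
For $B\succ0$ and $w\in\R^n$ let
\[
\varphi_B(w)=\min_u\bigl\{f(w)+\ip{\nabla f(w)}{u-w}+g(u)+\tfrac12\|u-w\|_B^2\bigr\}.
\]
The minimizer is denoted by $T_B(w)$, and $G_B(w)=B(w-T_B(w))$.
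\end{defin}

For $B=\gamma^{-1}I$ these are the envelope, the forward-backward step and the fixed-point residual of \cite{STP}.

\subsection{Basic inequalities}

\begin{prop}\label{prop:basic}
Let $p=T_B(w)$ and $G=G_B(w)$. Then
\begin{enumerate}
\item[(i)] $\varphi(p)-\varphi_B(w)=D(p,w)-\tfrac12\|p-w\|_B^2$;
\item[(ii)] $\varphi(u)\ge\varphi_B(w)+\ip{G}{u-w}+\tfrac12\|G\|_{B^{-1}}^2$ for all $u$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) restates the definitions. For (ii), optimality of $p$ gives $G-\nabla f(w)\in\partial g(p)$. By convexity,
\begin{align*}
\varphi(u)&\ge f(w)+\ip{\nabla f(w)}{u-w}+g(p)+\ip{G-\nabla f(w)}{u-p}\\
&=\varphi_B(w)-\tfrac12\|p-w\|_B^2+\ip{G}{u-w}+\ip{G}{w-p}.
\end{align*}
It remains to note that $\ip{G}{w-p}=\|p-w\|_B^2=\|G\|_{B^{-1}}^2$.
\end{proof}

Accelerated methods evaluate the gradient at a convex combination of the best point $x$ and an auxiliary point $z$. If the envelope is not small there, then $z$ is separated from the solutions with a margin.

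\begin{prop}\label{prop:margin}
Let $x\in\dom g$, $z\in\R^n$, $K\ge1$, $w=x+(z-x)/K$ and $G=G_B(w)$. Suppose that
\[
\varphi(x)-\varphi_\star>\eps>0\qquad\text{and}\qquad\varphi_B(w)\ge\varphi(x)-\tfrac{3\eps}{4K}.
\]
Then $G\ne0$, and every $x_\star\in X_\star$ satisfies
\[
\ip{G}{z-x_\star}\ge\sqrt{\eps K/2}\;\|G\|_{B^{-1}}.
\]
\end{prop}

\begin{proof}
Let $u=x+(x_\star-x)/K$. Then $u-w=(x_\star-z)/K$, and $\varphi(u)\le\varphi(x)-\eps/K$ by convexity. Proposition~\ref{prop:basic}(ii) gives
\[
\ip{G}{z-x_\star}\ge\tfrac\eps4+\tfrac K2\|G\|_{B^{-1}}^2.
\]
This excludes $G=0$. The arithmetic-geometric mean inequality gives the rest.
\end{proof}

The margin grows like $\sqrt K$, and this is the source of acceleration.

\subsection{Metric updates}
If $\varphi(T_B(w))$ exceeds $\varphi_B(w)$, then $B$ underestimates the curvature of $f$. In that case we add to $B$ twice the positive rank-one term of the BFGS formula:
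\begin{equation}\label{eq:update}
B^+=B+\frac{2\,yy^\top}{\ip ys},\qquad s=T_B(w)-w,\quad y=\nabla f(T_B(w))-\nabla f(w).
\end{equation}
Only the eigenvalues of $H$ above the initial scale of $B$ can cause such updates.

\begin{lem}\label{lem:metric}
Let $\beta>0$, $\delta\ge0$ and $B_0=\beta I$. For $j=0,1,\dots$ let $B_{j+1}$ be obtained from $B_j$ by \eqref{eq:update}, at a point $w_j$ with $\varphi(T_{B_j}(w_j))>\varphi_{B_j}(w_j)+\delta$. Then
\begin{enumerate}
\item[(i)] the updates are well defined, $B_{j+1}\succeq B_j$ and $\det B_{j+1}\ge2\det B_j$;
\item[(ii)] $\log\det(B_j/\beta)\le2\,d_\beta(32H)$ for every $j$ and every $H\in\cH(\delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
See Appendix~\ref{app:fbe}.
\end{proof}

\section{Regularized inscribed ellipsoids}\label{sec:loc}

The point $z$ will be a center of the polyhedron formed by the cuts of Proposition~\ref{prop:margin}. A center defined by volume would bring in the dimension. We use relative entropy instead.

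Fix $c\in\R^n$ and $\sigma>0$. For $z\in\R^n$ and $\Sigma\succ0$, let $E(z,\Sigma)=\{u\mid\|u-z\|_{\Sigma^{-1}}\le1\}$. Its support function is $b\mapsto\ip bz+\|b\|_\Sigma$. Define
\begin{equation}\label{eq:J}
J(z,\Sigma)=\frac12\Bigl(\frac{\|z-c\|^2+\tr\Sigma}{\sigma^2}-\log\det\frac{\Sigma}{\sigma^2}-n\Bigr).
\end{equation}
This is the relative entropy of the Gaussian $\mathcal N(z,\Sigma)$ with respect to $\mathcal N(c,\sigma^2I)$. It is nonnegative and vanishes at $(c,\sigma^2I)$.

\begin{defin}
For a closed convex set $\cP$ let
\[
V(\cP)=\inf\{J(z,\Sigma)\mid E(z,\Sigma)\subseteq\cP\}\in[0,\infty].
\]
If $V(\cP)<\infty$, a \emph{center} of $\cP$ is the first component of a minimizing pair.
\end{defin}

A finite infimum is attained, because $J$ has compact sublevel sets and the constraint is closed. Note that $V(\R^n)=0$.

\begin{lem}[Central cuts]\label{lem:cut}
Let $\cP$ be closed and convex with $V(\cP)<\infty$. Suppose that $E(z_0,\Sigma_0)\subseteq\cP$ and $J(z_0,\Sigma_0)\le V(\cP)+\eta$. Then, for every $a\ne0$,
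\[
V\bigl(\cP\cap\{u\mid\ip a{u-z_0}\le0\}\bigr)\ge V(\cP)+\log\tfrac{17}{16}-\eta.
\]
\end{lem}

\begin{proof}
See Appendix~\ref{app:loc}.
\end{proof}

\section{The quasi-Newton method}\label{sec:alg}

Algorithm~\ref{alg:cycle} attempts to reduce the gap from $2\eps$ to $\eps$ within a budget proportional to $K$. Each iteration lowers the objective, enlarges the metric, or adds a cut.

\begin{alg}[One attempt]\label{alg:cycle}
\emph{Input:} $x\in\dom g$, $c\in\R^n$, $R,\eps>0$ and an integer $K\ge1$. Set
\[
\beta=\frac{\eps K^2}{2R^2},\qquad\sigma^2=\frac{R^2}{K},\qquad B=\beta I,\qquad\cP=\R^n.
\]
\begin{enumerate}
\item[1.] If $V(\cP)>K$, return $x$ with \emph{success}.
\item[2.] Let $z$ be a center of $\cP$. Set $w=x+(z-x)/K$, $p=T_B(w)$ and $G=G_B(w)$.
\item[3.] \emph{Serious step.} If $\varphi(p)\le\varphi(x)-\frac{\eps}{2K}$, set $x\gets p$ and go to step 1.
\item[4.] \emph{Metric step.} If $\varphi(p)>\varphi_B(w)+\frac{\eps}{4K}$, update $B$ by \eqref{eq:update}. Then return $x$ with \emph{failure} if $\log\det(B/\beta)>K$, and go to step 1 otherwise.
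\item[5.] \emph{Null step.} If $G=0$, return $x$ with \emph{success}. Otherwise set $\cP\gets\cP\cap\{u\mid\ip G{u-z}\le0\}$ and go to step 1.
\end{enumerate}
\end{alg}

An iteration makes two calls, at $w$ and at $p$.

\begin{prop}\label{prop:cycle}
Suppose that the input satisfies $\varphi(x)-\varphi_\star\le2\eps$ and $\dist(c,X_\star)\le R$. Then
\begin{enumerate}
\item[(i)] Algorithm~\ref{alg:cycle} stops after at most $48K$ calls and never increases $\varphi(x)$;
\item[(ii)] in case of success, the returned point satisfies $\varphi(x)-\varphi_\star\le\eps$;
\item[(iii)] it succeeds if some $H\in\cH(\eps/(4K))$ satisfies $2\,d_\beta(32H)\le K$.
\end{enumerate}
\end{prop}

\begin{proof}
See Appendix~\ref{app:alg}.
\end{proof}

Since success is a certificate, the budget can be found by doubling.

\begin{alg}[Complete method]\label{alg:main}
\emph{Input:} $x^0\in\dom g$, the value $\varphi(x^0)$, a positive $\Delta\ge\varphi(x^0)-\varphi_\star$, and one of the following:
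\begin{enumerate}
\item[(a)] a positive $R\ge\dist(x^0,X_\star)$;
\item[(b)] $\mu>0$ such that $\varphi(x)-\varphi_\star\ge\frac\mu2\dist(x,X_\star)^2$ whenever $\varphi(x)\le\varphi(x^0)$.
\end{enumerate}
For $i=1,2,\dots$ perform stage $i$:
\begin{enumerate}
\item[1.] Set $\eps_i=2^{-i}\Delta$ and $x=x^{i-1}$. Let $(c_i,R_i)=(x^0,R)$ in case (a), and $(c_i,R_i)=(x^{i-1},2\sqrt{\eps_i/\mu})$ in case (b).
\item[2.] For $K=1,2,4,\dots$ run Algorithm~\ref{alg:cycle} on $(x,c_i,R_i,\eps_i,K)$ and replace $x$ by the returned point. At the first success, set $x^i=x$.
\end{enumerate}
\end{alg}

\begin{thm}\label{thm:main}
Suppose that Assumption~\ref{ass} holds and that $N(\eps_i,R_i)<\infty$ for all $i$. Then stage $i$ of Algorithm~\ref{alg:main} makes at most $1536\,N(\eps_i,R_i)$ calls, and $\varphi(x^i)-\varphi_\star\le2^{-i}\Delta$.
\end{thm}

\begin{proof}
By induction, $\varphi(x^{i-1})-\varphi_\star\le2\eps_i$. In both cases it follows that $\dist(c_i,X_\star)\le R_i$, so Proposition~\ref{prop:cycle} applies to every attempt of stage $i$.

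Let $N=N(\eps_i,R_i)$, let $H$ be as in Definition~\ref{def:N}, and let $K$ be the power of two in $[8N,16N)$. Then $H\in\cH(\eps_i/(64N))\subseteq\cH(\eps_i/(4K))$. Moreover $\beta/32=\eps_iK^2/(64R_i^2)\ge\eps_iN^2/R_i^2$, so
\[
2\,d_\beta(32H)=2\,d_{\beta/32}(H)\le2N\le K.
\]
Hence the stage ends at the latest with this $K$, and $x^i$ has the stated accuracy. The number of calls is at most $48(1+2+\dots+K)\le48\cdot32N$.
\end{proof}

\begin{rem}[Cost of an iteration]\label{rem:cost}
\leavevmode
\begin{enumerate}
\item[(i)] An attempt stores $O(K)$ vectors. It has $B=\beta I+UU^\top$, where $U$ has at most $3K$ columns.
\item[(ii)] By the optimality condition, $T_B(w)=\prox_{g/\beta}\bigl(w-\beta^{-1}(\nabla f(w)+U\xi)\bigr)$ with $\xi=U^\top(T_B(w)-w)$. This is a strongly monotone equation for $\xi$ in at most $3K$ unknowns \cite{BFO}. Solving it takes proximal evaluations but no further calls.
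\item[(iii)] The problem defining the center is convex in $(z,\Sigma^{1/2})$, with one second-order cone constraint per cut. The constraints involve only the span of the cut normals. By Fischer's determinant inequality, one may take $z-c$ in this span and $\Sigma=\sigma^2I$ on its orthogonal complement. The problem thus has $O(K^2)$ unknowns. By Lemma~\ref{lem:cut}, solving it to a small constant accuracy changes only the constants above.
\end{enumerate}
\end{rem}

In the rest of this section $0<\eps\le\Delta/2$, and ``calls'' means the calls made in the first $\lceil\log_2(\Delta/\eps)\rceil$ stages. After these stages the gap is at most $\eps$.

\subsection{Convergence in the smooth case}

\begin{cor}[Sublinear rates]\label{cor:smooth}
Let $H$ be any matrix satisfying \eqref{eq:H}, and let $\lambda_j=\lambda_j(H)$. In case (a):
\begin{enumerate}
\item[(i)] the number of calls is bounded by \eqref{eq:main} for every $r\ge0$;
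\item[(ii)] if $\lambda_j\le Aj^{-\alpha}$ for all $j$, with $\alpha>0$, the number of calls is
\[
O_\alpha\bigl((AR^2/\eps)^{1/(2+\alpha)}+\log(\Delta/\eps)\bigr).
\]
In particular, this holds with $\alpha=1$ and $A=\tr H$.
\end{enumerate}
\end{cor}

\begin{cor}[Linear rates]\label{cor:linear}
Let $H$ and $\lambda_j$ be as above. In case (b), the number of calls is $O(\Gamma\log(\Delta/\eps))$, where
\[
\Gamma=1+\min\Bigl\{\Bigl(\frac{\tr H}{\mu}\Bigr)^{1/3},\ \min_{r\ge0}\Bigl(\sqrt{\frac{\lambda_{r+1}}{\mu}}+r\log_+\frac{4\lambda_1}{\mu}\Bigr)\Bigr\}.
\]
\end{cor}

\begin{proof}[Proof of Corollaries~\ref{cor:smooth} and \ref{cor:linear}]
See Appendix~\ref{app:alg}.
\end{proof}

\begin{es}
Let $f(x)=\sum_i\ell_i(\ip{a_i}{x})$ with $0\le\ell_i''\le1$, and let $A$ be the matrix with rows $a_i^\top$. This covers least squares and the logistic loss. Here $H=A^\top A$ satisfies \eqref{eq:H}. For any convex regularizer or constraint $g$, the leading term in the number of calls is $(\|A\|_F^2R^2/\eps)^{1/3}$. This is smaller than the accelerated bound $(\|A\|^2R^2/\eps)^{1/2}$ as soon as the latter exceeds the stable rank $\|A\|_F^2/\|A\|^2$.
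\end{es}

\subsection{Convergence in the nonsmooth case}
The algorithm needs no modification when $f$ has kinks.

\begin{cor}\label{cor:nonsmooth}
Consider case (a).
\begin{enumerate}
\item[(i)] Suppose that $D(x',x)\le\frac L2\|x'-x\|^2+2M\|\Pi(x'-x)\|$ for all $x,x'$, where $\Pi$ is an orthogonal projector of rank $r$. Then the number of calls is
\[
O\bigl(\sqrt{LR^2/\eps}+(1+r\log(2+MR/\eps))\log(\Delta/\eps)\bigr).
\]
\item[(ii)] If $f(x)=h(Ax)$ with $h$ convex and $M$-Lipschitz, the number of calls is $O(M\|A\|_FR/\eps+\log(\Delta/\eps))$.
\end{enumerate}
\end{cor}

\begin{proof}
See Appendix~\ref{app:alg}.
\end{proof}

The hypothesis in (i) holds if $f$ is $L$-smooth along $\ker\Pi$ and $M$-Lipschitz along the range of $\Pi$. It also holds if $f$ is the sum of an $L$-smooth convex function and an $M$-Lipschitz convex function of $\Pi x$. The method is told none of $L$, $M$, $\Pi$, $h$ or $A$.

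\section{Lower bounds}\label{sec:low}

We now consider arbitrary deterministic methods with $x^0=0$. They may know all the parameters of the problem class. The first bound is the classical one \cite{NY}, placed in the leading eigenspace of $H$.

\begin{prop}\label{prop:lower}
Let $H\succeq0$, $R>0$ and $k\ge0$. For every deterministic method making $k$ calls, there is a convex quadratic $f$ with $\nabla^2f\preceq H$ such that, for $g=0$, we have $\dist(0,X_\star)\le R$ and the output $\hat x$ satisfies
\[
\varphi(\hat x)-\varphi_\star\ge\frac{\lambda_{2k+2}(H)R^2}{8(k+1)^2}.
\]
\end{prop}

\begin{proof}
See Appendix~\ref{app:low}.
\end{proof}

\begin{thm}[Near-optimality for every spectrum]\label{thm:opt}
Fix $H$, $R$ and $\eps$. Suppose that some deterministic method reaches accuracy $\eps$ with $k$ calls on all convex quadratics with $\nabla^2f\preceq H$, $g=0$ and $\dist(0,X_\star)\le R$. Then Algorithm~\ref{alg:main}, with input (a) and $\Delta\ge2\eps$, reaches accuracy $\eps$ with
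\[
O\bigl((k+1)\log(2+\lambda_1(H)R^2/\eps)\log(\Delta/\eps)\bigr)
\]
calls on every problem \eqref{eq:P} that satisfies Assumption~\ref{ass}, \eqref{eq:H} and $\dist(x^0,X_\star)\le R$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:lower}, $\lambda_{2k+2}(H)R^2/\eps\le8(k+1)^2$. Take $r=2k+1$ in \eqref{eq:main}.
\end{proof}

If $\lambda_j=Aj^{-\alpha}$ and $n\ge2k+2$, Proposition~\ref{prop:lower} gives an error of order at least $AR^2/k^{2+\alpha}$. If $H$ is $\tau/(2k+2)$ times a projector of rank $2k+2$, it gives an error of order at least $\tr(H)R^2/k^3$. So the leading term of Corollary~\ref{cor:smooth}(ii) is optimal up to constants.

It matters that a single matrix bounds the curvature at all points. The next construction follows the local smoothing idea of \cite{GN}.

\begin{prop}\label{prop:pointwise}
Let $\tau,R>0$, $k\ge0$, $m=k+1$ and $n\ge2m$. Let $g$ be the indicator of the ball of radius $R$ about $0$. For every deterministic method making $k$ calls, there is a convex $f\in C^2$ with $\tr\nabla^2f(x)\le\tau$ for all $x$, such that the output satisfies
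\[
\varphi(\hat x)-\varphi_\star\ge\frac{\tau R^2}{16e^2(3+\log m)\,m^2}.
\]
\end{prop}

\begin{proof}
See Appendix~\ref{app:low}.
\end{proof}

\section{Conclusions}

For a fixed smoothness matrix, convex composite problems require no more gradient evaluations than quadratic ones, up to logarithmic factors. One quasi-Newton method attains this complexity for all matrices at once. It improves on the rate of accelerated forward-backward splitting whenever the spectrum decays.

The result concerns oracle complexity, and we have not tested the method numerically. We do not claim the same bounds for BFGS, for L-BFGS, or for the line-search scheme of \cite{STP}. It remains open whether they can be attained with a bounded number of Euclidean proximal evaluations per gradient, and whether the center can be replaced by a closed-form update.

\begin{thebibliography}{99}
\bibitem{AL} O. Axelsson and G. Lindskog, On the rate of convergence of the preconditioned conjugate gradient method, \emph{Numer. Math.} 48 (1986).
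\bibitem{BT} A. Beck and M. Teboulle, A fast iterative shrinkage-thresholding algorithm for linear inverse problems, \emph{SIAM J. Imaging Sci.} 2 (2009).
\bibitem{BFO} S. Becker, J. Fadili and P. Ochs, On quasi-Newton forward-backward splitting: proximal calculus and convergence, \emph{SIAM J. Optim.} 29 (2019).
\bibitem{BL} S. Bubeck and Y. T. Lee, Black-box optimization with a politician, \emph{ICML}, 2016.
\bibitem{BN} R. H. Byrd and J. Nocedal, A tool for the analysis of quasi-Newton methods with application to unconstrained minimization, \emph{SIAM J. Numer. Anal.} 26 (1989).
\bibitem{DGN} O. Devolder, F. Glineur and Yu. Nesterov, First-order methods of smooth convex optimization with inexact oracle, \emph{Math. Program.} 146 (2014).
\bibitem{DR} N. Doikov and A. Rodomanov, Polynomial preconditioning for gradient methods, \emph{ICML}, 2023.
\bibitem{GNT} R. Gilad-Bachrach, A. Navot and N. Tishby, Bayes and Tukey meet at the center point, \emph{COLT}, 2004.
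\bibitem{Gl} E. Gladin et al., Solving smooth min-min and min-max problems by mixed oracle algorithms, \emph{MOTOR}, 2021.
\bibitem{GN} C. Guzm\'an and A. Nemirovski, On lower complexity bounds for large-scale smooth convex optimization, \emph{J. Complexity} 31 (2015).
\bibitem{JM} R. Jiang and A. Mokhtari, Accelerated quasi-Newton proximal extragradient: faster rate for smooth convex optimization, \emph{NeurIPS}, 2023.
\bibitem{JJM} Q. Jin, R. Jiang and A. Mokhtari, Non-asymptotic global convergence analysis of BFGS with the Armijo-Wolfe line search, \emph{NeurIPS}, 2024.
\bibitem{KOS} I. Karmarkar, L. O'Carroll and A. Sidford, Solving zero-sum games with fewer matrix-vector products, \emph{FOCS}, 2025.
\bibitem{Ke} J. Kelner, A. Marsden, V. Sharan, A. Sidford, G. Valiant and H. Yuan, Big-step-little-step: efficient gradient methods for objectives with multiple scales, \emph{COLT}, 2022.
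\bibitem{Kh} L. G. Khachiyan, An inequality for the volume of inscribed ellipsoids, \emph{Discrete Comput. Geom.} 5 (1990).
\bibitem{Lan} G. Lan, Bundle-level type methods uniformly optimal for smooth and nonsmooth convex optimization, \emph{Math. Program.} 149 (2015).
\bibitem{LSS} J. D. Lee, Y. Sun and M. A. Saunders, Proximal Newton-type methods for minimizing composite functions, \emph{SIAM J. Optim.} 24 (2014).
\bibitem{Liu} Y. Liu et al., Accelerated gradient algorithms with adaptive subspace search for instance-faster optimization, arXiv:2312.03218.
\bibitem{MP} A. Mokhtari and F. Patitucci, Improved gradient complexity for quasi-Newton proximal extragradient methods via certified curvature reuse, arXiv:2610.40608.
\bibitem{NY} A. S. Nemirovski and D. B. Yudin, \emph{Problem Complexity and Method Efficiency in Optimization}, Wiley, 1983.
\bibitem{Ne13} Yu. Nesterov, Gradient methods for minimizing composite functions, \emph{Math. Program.} 140 (2013).
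\bibitem{Ne15} Yu. Nesterov, Universal gradient methods for convex optimization problems, \emph{Math. Program.} 152 (2015).
\bibitem{RN} A. Rodomanov and Yu. Nesterov, New results on superlinear convergence of classical quasi-Newton methods, \emph{J. Optim. Theory Appl.} 188 (2021).
\bibitem{STP} L. Stella, A. Themelis and P. Patrinos, Forward-backward quasi-Newton methods for nonsmooth optimization problems, \emph{Comput. Optim. Appl.} 67 (2017); arXiv:1604.08096.
\bibitem{TKE} S. P. Tarasov, L. G. Khachiyan and I. I. Erlikh, The method of inscribed ellipsoids, \emph{Soviet Math. Dokl.} 37 (1988).
\end{thebibliography}

\appendix

\section{Proofs of Section~\ref{sec:fbe}}\label{app:fbe}

\begin{proof}[Proof of Lemma~\ref{lem:metric}]
Consider one update and drop the index. Let $p=T_B(w)$. By Proposition~\ref{prop:basic}(i),
\begin{equation}\label{eq:fail}
\ip ys=D(p,w)+D(w,p)\ge D(p,w)>\tfrac12\|s\|_B^2+\delta.
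\end{equation}
Hence $\ip ys>0$, the update is well defined, and $B^+\succeq B$. The Cauchy--Schwarz inequality and \eqref{eq:fail} give
\[
\frac{\det B^+}{\det B}=1+\frac{2\|y\|_{B^{-1}}^2}{\ip ys}\ge1+\frac{2\ip ys}{\|s\|_B^2}\ge2.
\]
This proves (i).

For (ii), let $M$ have the eigenvectors of $H$ and the eigenvalues $\max\{32\lambda_i(H),\beta\}$. Then $M\succeq32H$, $M\succeq\beta I$ and $\log\det(M/\beta)=d_\beta(32H)$. For every $v$, convexity and $H\in\cH(\delta)$ give
\[
f(w)+\ip{\nabla f(w)}{p+v-w}\le f(p+v)\le f(p)+\ip{\nabla f(p)}v+\tfrac1{64}\|v\|_M^2+\delta.
\]
That is, $0\le D(p,w)+\delta+\ip yv+\frac1{64}\|v\|_M^2$. Choosing $v=-32M^{-1}y$ and using \eqref{eq:fail}, we obtain
\[
16\|y\|_{M^{-1}}^2\le D(p,w)+\delta\le2\ip ys.
\]
So each update increases $\tr(M^{-1}B)$ by at most $1/4$, and $\tr(M^{-1}B_j)\le n+j/4$.

Put $\ell=\log\det(B_j/\beta)$. By (i), $\ell\ge j\log2\ge j/2$. Applying $\log t\le t-1$ to the eigenvalues of $M^{-1}B_j$ yields
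\[
\ell=d_\beta(32H)+\log\det(M^{-1}B_j)\le d_\beta(32H)+j/4\le d_\beta(32H)+\ell/2.\qedhere
\]
\end{proof}

\section{Proofs of Section~\ref{sec:loc}}\label{app:loc}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
Let $E(z_1,\Sigma_1)$ be any ellipsoid in the cut set, and write $J_i=J(z_i,\Sigma_i)$. It suffices to show that
\begin{equation}\label{eq:goal}
2V(\cP)\le J_0+J_1-\log\tfrac{17}{16}.
\end{equation}
By simultaneous diagonalization, $\Sigma_0=FF^\top$ and $\Sigma_1=F\Lambda^2F^\top$ with $F$ invertible and $\Lambda\succ0$ diagonal. Set $\bar z=(z_0+z_1)/2$, $h=z_1-z_0$, and
\[
\Sigma_\#=F\Lambda F^\top,\qquad\Sigma'=\Sigma_\#+\tfrac18hh^\top,\qquad\Sigma''=F\bigl(\tfrac{I+\Lambda}2\bigr)^2F^\top.
\]

We first show that $E(\bar z,\Sigma')$ and $E(\bar z,\Sigma'')$ lie in $\cP$. Fix $b\in\R^n$, and let $s_i=\|b\|_{\Sigma_i}$ and $t=\ip bh$. The support function of $\cP$ at $b$ is at least
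\begin{equation}\label{eq:supp}
\max_{i=0,1}\{\ip b{z_i}+s_i\}=\ip b{\bar z}+\frac{s_0+s_1}2+\frac{|t+s_1-s_0|}2.
\end{equation}
The triangle inequality gives $\|b\|_{\Sigma''}\le(s_0+s_1)/2$. The Cauchy--Schwarz inequality gives $\|b\|_{\Sigma_\#}^2\le s_0s_1$. Since $t^2\le2(s_1-s_0)^2+2(t+s_1-s_0)^2$,
\[
\|b\|_{\Sigma'}^2\le s_0s_1+\frac{t^2}8\le\Bigl(\frac{s_0+s_1}2\Bigr)^2+\Bigl(\frac{t+s_1-s_0}2\Bigr)^2.
\]
Thus the support functions of both ellipsoids are bounded by \eqref{eq:supp}, which proves the inclusions.

Next we evaluate $J$ on these ellipsoids. We have
\[
\|\bar z-c\|^2+\tfrac14\|h\|^2=\tfrac12\bigl(\|z_0-c\|^2+\|z_1-c\|^2\bigr),\qquad\Sigma_\#\preceq\Sigma''\preceq\tfrac12(\Sigma_0+\Sigma_1).
\]
So for both ellipsoids the term $\|z-c\|^2+\tr\Sigma$ in \eqref{eq:J} is at most the average of its values at $(z_0,\Sigma_0)$ and $(z_1,\Sigma_1)$. Also, $\log\det\Sigma_\#$ is the average of $\log\det\Sigma_0$ and $\log\det\Sigma_1$. Therefore
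\begin{align}
2V(\cP)\le2J(\bar z,\Sigma')&\le J_0+J_1-\log\bigl(1+\tfrac18\|h\|_{\Sigma_\#^{-1}}^2\bigr),\label{eq:one}\\
2V(\cP)\le2J(\bar z,\Sigma'')&\le J_0+J_1-\sum_j\log\frac{(1+\Lambda_{jj})^2}{4\Lambda_{jj}}.\label{eq:two}
\end{align}

Finally, let $\rho=\|a\|_{\Sigma_1}/\|a\|_{\Sigma_0}$. Since $E(z_1,\Sigma_1)$ satisfies the cut, $\ip ah\le-\|a\|_{\Sigma_1}$. Hence
\[
\|h\|_{\Sigma_\#^{-1}}^2\ge\frac{\ip ah^2}{\|a\|_{\Sigma_\#}^2}\ge\frac{\|a\|_{\Sigma_1}^2}{\|a\|_{\Sigma_0}\|a\|_{\Sigma_1}}=\rho.
\]
If $\rho\ge1/2$, then \eqref{eq:one} gives \eqref{eq:goal}. If $\rho<1/2$, then some $\Lambda_{jj}$ is less than $1/2$. The corresponding term of the sum in \eqref{eq:two} is at least $\log\frac98$, and the other terms are nonnegative. Again \eqref{eq:goal} follows.
\end{proof}

\section{Proofs of Section~\ref{sec:alg}}\label{app:alg}

\begin{proof}[Proof of Proposition~\ref{prop:cycle}]
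(i) Only serious steps change $x$. Each lowers $\varphi(x)$ by at least $\eps/(2K)$, so there are at most $4K$ of them. By Lemma~\ref{lem:metric}(i), there are at most $K/\log2+1\le3K$ metric steps. By Lemma~\ref{lem:cut}, each cut increases $V(\cP)$ by at least $\log\frac{17}{16}>\frac1{17}$. Null steps occur only while $V(\cP)\le K$, so there are at most $17K$ of them. This makes at most $24K$ iterations, with two calls each.

(ii) Suppose that the returned point has gap larger than $\eps$. By monotonicity, so had $x$ throughout the attempt. At a null step the tests of steps 3 and 4 have both failed, so
\[
\varphi_B(w)\ge\varphi(p)-\tfrac\eps{4K}>\varphi(x)-\tfrac{3\eps}{4K}.
\]
Thus Proposition~\ref{prop:margin} applies at every null step. In particular $G\ne0$ there, and the algorithm must have stopped with $V(\cP)>K$.

Let $B$ be the final metric, and let $x_\star\in X_\star$ satisfy $\|x_\star-c\|\le R$. Put
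\[
\Sigma_\star=\tfrac{\eps K}2B^{-1}=\sigma^2\beta B^{-1}.
\]
Consider a cut made with the data $G_j$, $z_j$ and $B_j$. Since $B_j\preceq B$, Proposition~\ref{prop:margin} gives
\[
\ip{G_j}{x_\star}+\|G_j\|_{\Sigma_\star}\le\ip{G_j}{x_\star}+\sqrt{\eps K/2}\,\|G_j\|_{B_j^{-1}}\le\ip{G_j}{z_j}.
\]
Hence $E(x_\star,\Sigma_\star)\subseteq\cP$. We have $\tr(\beta B^{-1})\le n$, and $\log\det(B/\beta)\le K$ because the attempt did not fail. Therefore
\[
V(\cP)\le J(x_\star,\Sigma_\star)\le\tfrac12\bigl(R^2/\sigma^2+\log\det(B/\beta)\bigr)\le K,
\]
a contradiction.

(iii) By Lemma~\ref{lem:metric}(ii) with $\delta=\eps/(4K)$, we always have $\log\det(B/\beta)\le K$. So the attempt cannot fail, and by (i) it stops.
\end{proof}

The corollaries use two bounds on $d_\beta$. First,
\begin{equation}\label{eq:d1}
d_\beta(H)\le r\log_+(\lambda_1(H)/\beta)\qquad\text{if }\lambda_{r+1}(H)\le\beta.
\end{equation}
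Second, $\sum_{j\ge1}\log_+(t/j)=\log(t^{\lfloor t\rfloor}/\lfloor t\rfloor!)\le t$ for $t>0$. With $t=(A/\beta)^{1/\alpha}$ this gives
\begin{equation}\label{eq:d2}
d_\beta(H)\le\alpha(A/\beta)^{1/\alpha}\qquad\text{if }\lambda_j(H)\le Aj^{-\alpha}\text{ for all }j.
\end{equation}
The hypothesis of \eqref{eq:d2} always holds with $\alpha=1$ and $A=\tr H$.

Let $m=\lceil\log_2(\Delta/\eps)\rceil$. Then $m=O(\log(\Delta/\eps))$ and $\eps_m>\eps/2$, and $\sum_{i\le m}\eps_i^{-a}=O_a(\eps^{-a})$ for $a>0$. By Theorem~\ref{thm:main}, it remains in each case to bound $N$ and to sum over the stages.

\begin{proof}[Proof of Corollaries~\ref{cor:smooth} and \ref{cor:linear}]
Write $q=R_i^2/\eps_i$, so that the threshold in Definition~\ref{def:N} is $K^2/q$. By \eqref{eq:d1}, every integer $K\ge\max\{1,\sqrt{\lambda_{r+1}q},\,r\log_+(\lambda_1q)\}$ satisfies the condition there. Hence
\[
N(\eps_i,R_i)\le1+\sqrt{\lambda_{r+1}q}+r\log_+(\lambda_1q).
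\]
If $\lambda_j\le Aj^{-\alpha}$, then by \eqref{eq:d2} the condition holds when $\alpha(Aq/K^2)^{1/\alpha}\le K$. Hence
\[
N(\eps_i,R_i)\le1+(\alpha^\alpha Aq)^{1/(2+\alpha)}.
\]
In case (a), $q=R^2/\eps_i$, and summing over $i\le m$ proves Corollary~\ref{cor:smooth}. In case (b), $q=4/\mu$ at every stage, which proves Corollary~\ref{cor:linear}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonsmooth}]
With $\delta=\eps_i/(64K)$, we have $2Mt\le\delta+\frac12\theta t^2$ for all $t$, where $\theta=128M^2K/\eps_i$.

(i) It follows that $H=LI+\theta\Pi\in\cH(\delta)$. If $K\ge\max\{1,\sqrt{LR^2/\eps_i}\}$, then \eqref{eq:d1} gives
\[
d_{\eps_iK^2/R^2}(H)\le r\log(1+128M^2R^2/\eps_i^2).
\]
Thus $N(\eps_i,R)\le1+\sqrt{LR^2/\eps_i}+r\log(1+128M^2R^2/\eps_i^2)$.

(ii) Every subgradient of $f$ has the form $A^\top v$ with $\|v\|\le M$, so $D(x',x)\le2M\|A(x'-x)\|$. Hence $H=\theta A^\top A\in\cH(\delta)$. By \eqref{eq:d2} with $\alpha=1$,
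\[
d_{\eps_iK^2/R^2}(H)\le\frac{128M^2\|A\|_F^2R^2}{\eps_i^2K}.
\]
Thus $N(\eps_i,R)\le1+\sqrt{128}\,M\|A\|_FR/\eps_i$.

In both cases, summing over $i\le m$ gives the claim.
\end{proof}

\section{Proofs of Section~\ref{sec:low}}\label{app:low}

Both proofs use a resisting oracle. Let $m=k+1$, let $x_1,\dots,x_k$ be the query points, and let $x_m=\hat x$. Fix a subspace of dimension $2m$. Once $x_j$ is known, choose in this subspace a unit vector $v_j$ orthogonal to $x_1,\dots,x_j$ and to $v_1,\dots,v_{j-1}$. Then
\begin{equation}\label{eq:orth}
\ip{v_i}{x_j}=0\qquad\text{for }i\ge j.
\end{equation}
The construction is consistent provided that the reply at $x_j$ depends only on $v_1,\dots,v_j$.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $L=\lambda_{2m}(H)$, which we may assume positive. Use the subspace spanned by $2m$ leading eigenvectors of $H$. Let $t_0=R/\sqrt m$ and $t_i=\ip{v_i}x$ for $i\ge1$, and define
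\[
f(x)=\frac L8\sum_{i=1}^m(t_{i-1}-t_i)^2.
\]
Then $\nabla^2f\preceq L\sum_iv_iv_i^\top\preceq H$. By \eqref{eq:orth}, the terms with $i>j$ and their gradients vanish at $x_j$, so the replies are consistent.

The point $t_0\sum_iv_i$ has norm $R$ and value $0$. At $\hat x$ we have $t_m=0$, so the $m$ differences sum to $t_0$. Hence $f(\hat x)\ge Lt_0^2/(8m)=LR^2/(8m^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pointwise}]
Let $p=3+\log m$ and $\rho=R/(4m^{3/2})$. For $u\in\R^m$, let $S(u)$ be the unique number $t$ such that
\[
\sum_{i=1}^m\omega_i^p=1,\qquad\omega_i=\max\{0,\,1+(u_i-t)/\rho\}.
\]
Then $0\le\omega_i\le1$ and $\max_iu_i\le S(u)<\max_iu_i+\rho$. By the implicit function theorem, $S$ is of class $C^2$, with
\[
\nabla S=\pi,\qquad\pi_i=\frac{\omega_i^{p-1}}{\sum_l\omega_l^{p-1}},\qquad\nabla^2S=\frac{p-1}{\rho\sum_l\omega_l^{p-1}}\sum_i\omega_i^{p-2}(e_i-\pi)(e_i-\pi)^\top.
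\]
So $S$ is convex. We have $\|e_i-\pi\|^2\le2$ and $\sum_l\omega_l^{p-1}\ge1$. H\"older's inequality gives $\sum_i\omega_i^{p-2}\le m^{2/p}\le e^2$. Hence $\tr\nabla^2S\le2e^2p/\rho$.

Let $u_i(x)=\ip{v_i}x-2\rho i$ and $f(x)=\frac{\tau\rho}{2e^2p}S(u(x))$, so that $\tr\nabla^2f\le\tau$. For $i>j$, \eqref{eq:orth} gives $u_i(x_j)\le u_j(x_j)-2\rho\le S(u(x_j))-2\rho$. Thus $\omega_i$ vanishes near $x_j$, and the replies are consistent.

At the output, $S(u(\hat x))\ge u_m(\hat x)=-2\rho m=-R/(2\sqrt m)$. At the feasible point $-(R/\sqrt m)\sum_iv_i$, we have $S<-R/\sqrt m$. Therefore
\[
\varphi(\hat x)-\varphi_\star\ge\frac{\tau\rho}{2e^2p}\cdot\frac{R}{2\sqrt m}=\frac{\tau R^2}{16e^2p\,m^2}.\qedhere
\]
\end{proof}

\end{document}
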